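\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\dif}{\,\mathrm{d}}
\newcommand*{\Scales}{\mathbf{S}}
\newcommand*{\BL}{\mathrm{BL}}
\newcommand*{\Id}{\mathrm{Id}}
\newcommand*{\avg}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Cancellation for singular Brascamp--Lieb forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every singular Brascamp--Lieb form with one kernel and every tuple of exponents we decide whether the norm of its truncation to $N$ scales is $o(N)$.
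For finite exponents this holds whenever the underlying Brascamp--Lieb constant is finite, with a power saving and uniformly in all the linear maps involved.
This extends the cancellation theorems of Tao, Zorin-Kranich, and Durcik, Kova\v{c} and Thiele from H\"older scaling to arbitrary Brascamp--Lieb data.
The key step is the construction of an inner product in which a single scale is $L^{p}$ improving with constants independent of the maps.
\end{abstract}
\maketitle

\section{Introduction}
Fix finite-dimensional Euclidean spaces $V,H_{1},\dots,H_{m}$, put $Y:=V\times\R^{d}$, and let $L_{j}:Y\to H_{j}$ be surjective linear maps.
A kernel $K$ on $\R^{d}$ determines the \emph{singular Brascamp--Lieb form}
\begin{equation}
\label{eq:form}
\Lambda_{K}(F_{1},\dots,F_{m}) := \int_{\R^{d}}\int_{V} \prod_{j=1}^{m} F_{j}(L_{j}(x,t))\, K(t) \dif x \dif t.
\end{equation}
Coifman--Meyer forms, twisted paraproducts, and the multilinear and simplex Hilbert transforms are all of this kind.
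We identify $V$ with the null space of the projection $\pi(x,t):=t$.
The inputs are bounded Borel functions with compact support, and $\|\cdot\|_{\infty}$ is the supremum norm.

Let $1\leq p_{j}\leq\infty$.
The Dirac mass is a Calder\'on--Zygmund kernel, so estimates for \eqref{eq:form} have to be measured against the best constant $\BL$ in the Brascamp--Lieb inequality
\begin{equation}
\label{eq:BL}
\int_{V} \prod_{j=1}^{m} |F_{j}(L_{j}x)| \dif x \leq \BL \prod_{j=1}^{m}\|F_{j}\|_{p_{j}}.
\end{equation}
We assume throughout that $\BL<\infty$.

A \emph{bump of scale} $k\in\Z$ is a function $\psi_{k}$ supported in $\{|t|\leq 2^{k}\}$ with
\[
|\psi_{k}|\leq 2^{-dk},\qquad |\nabla\psi_{k}|\leq 2^{-(d+1)k},\qquad \int\psi_{k}=0.
\]
We fix an arbitrary bump of each scale and write $\Lambda_{k}:=\Lambda_{\psi_{k}}$.
This covers smooth truncations of any kernel with $\|\hat K\|_{\infty}\leq1$, $|K(t)|\leq|t|^{-d}$, and $|\nabla K(t)|\leq|t|^{-d-1}$.
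Indeed, let $\chi\geq0$ be smooth, supported in the unit ball and equal to $1$ near the origin.
Put $\chi_{k}:=\chi(2^{-k}\cdot)$ and $\varphi_{k}:=\langle K,\chi_{k}\rangle\chi_{k}/\int\chi_{k}$.
Since $\langle K,\chi_{k}\rangle=O(1)$, each $K(\chi_{k}-\chi_{k-1})-\varphi_{k}+\varphi_{k-1}$ is a bounded multiple of a bump, and the sum of these functions over $a<k\leq b$ differs from $K(\chi_{b}-\chi_{a})$ by $O(1)$ in $L^{1}$.

Applying \eqref{eq:BL} for each fixed $t$ gives
\begin{equation}
\label{eq:trivial}
\sum_{k\in\Scales}|\Lambda_{k}(F_{1},\dots,F_{m})| \lesssim_{d} |\Scales|\, \BL \prod_{j=1}^{m}\|F_{j}\|_{p_{j}}
\end{equation}
for every finite set $\Scales\subset\Z$.
Our first result says that for finite exponents this is never sharp.

\begin{theorem}
\label{thm:main}
Let $1\leq p_{1},\dots,p_{m}<\infty$.
There exist $\epsilon>0$ and $C<\infty$, depending only on $\dim V$, $d$, and $p_{1},\dots,p_{m}$, such that for all maps $L_{j}$ and all finite sets $\Scales\subset\Z$
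\begin{equation}
\label{eq:main}
\sum_{k\in\Scales}|\Lambda_{k}(F_{1},\dots,F_{m})| \leq C |\Scales|^{1-\epsilon}\, \BL \prod_{j=1}^{m}\|F_{j}\|_{p_{j}}.
\end{equation}
\end{theorem}

In particular, $(\Lambda_{k})_{k\in\Z}$ is a bounded multilinear map into $\ell^{r}(\Z)$ for $r>1/\epsilon$.
No nondegeneracy is assumed, and $C$ does not deteriorate when the maps degenerate.
By the method of rotations, the saving therefore persists for truncations of rough kernels $\Omega(t/|t|)|t|^{-d}$ with odd $\Omega\in L^{1}$.

If some exponents are infinite, cancellation can fail, and linear algebra tells exactly when.
For a subspace $U\subset Y$ let
\[
\Delta(U) := \dim U - \sum_{j=1}^{m} p_{j}^{-1}\dim L_{j}U,
\]
and call $U$ \emph{critical} if $\Delta(U)=d$.
By Lemma~\ref{lem:critical} there is a smallest critical subspace, which we denote by $W$.

\begin{theorem}
\label{thm:criterion}
Let $1\leq p_{1},\dots,p_{m}\leq\infty$.
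If
\begin{equation}
\label{eq:criterion}
\pi(W\cap\ker L_{j})=\R^{d}\qquad\text{for } j=1,\dots,m,
\end{equation}
then \eqref{eq:main} holds with $\epsilon>0$ depending only on $\dim V$, $d$, and the exponents, and with $C$ depending also on the maps $L_{j}$.
If \eqref{eq:criterion} fails, then there is a Riesz kernel whose truncation to $N$ scales yields a form of norm at least $cN$, for some $c>0$ and all large $N$.
\end{theorem}

Condition \eqref{eq:criterion} says that on $W$ no nonzero linear functional of $t$ can be read off from the argument of a single function.
It is automatic for the indices with $p_{j}<\infty$.
It is strictly stronger than the necessary condition $\pi(\ker L_{j})=\R^{d}$ from \cite[\S2]{DT}.
For example, for the triangular form with integrand $F_{1}(y_{2},y_{3})F_{2}(y_{1},y_{3})F_{3}(y_{1},y_{2})K(y_{1}+y_{2}+y_{3})$ and exponents $(2,2,\infty)$ one finds $W=\{y_{3}=0\}$, and \eqref{eq:criterion} fails for $j=3$.

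An $o(|\Scales|)$ bound was proved by Tao \cite{Tao} for the multilinear Hilbert transform and by Zorin-Kranich \cite{ZK} for the simplex Hilbert transform.
For the latter, Durcik, Kova\v{c} and Thiele \cite{DKT} obtained a power saving.
In these results \eqref{eq:BL} is H\"older's inequality.
A simple form to which they do not apply is
\[
\int_{\R}\int_{\R^{4}} \prod_{j=1}^{4} F_{j}(x_{(j)}+a_{j}t) \dif x \frac{\dif t}{t},
\qquad F_{j}\in L^{3}(\R^{3}),\quad a_{j}\in\R^{3},
\]
where $x_{(j)}$ is $x$ without its $j$-th coordinate.
Here \eqref{eq:BL} is the Loomis--Whitney inequality.
For generic $a_{j}$ any two of the four arguments determine $t$, so the functions cannot be grouped into a form of H\"older type.

Durcik and Thiele \cite{DT} point out the lack of a general criterion for singular Brascamp--Lieb inequalities comparable to that of Bennett, Carbery, Christ and Tao \cite{BCCT1,BCCT2} for \eqref{eq:BL}.
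Becker, Durcik and Lin \cite{BDL} classified the trilinear forms and observed that the classification problem is wild for $m\geq4$.
Theorem~\ref{thm:criterion} provides a criterion for all $m$ at the level of cancellation, and its proof needs no classification.

We do not obtain bounds independent of $\Scales$, and for the simplex Hilbert transform itself we do not improve the exponent of \cite{DKT}.
Such bounds were recently proved for the triangular Hilbert transform \cite{OAI1,THT} and the trilinear Hilbert transform with slopes $1,2,3$ \cite{OAI2}.
We do not know whether \eqref{eq:criterion} implies them in general.
A positive answer would contain the simplex conjecture.

For bounded functions, cancellation follows from a short induction (Section~\ref{sec:tree}).
The problem is to pass to $L^{p_{j}}$.
Interpolation between admissible tuples of exponents, used in \cite{ZK}, is not available, since there may be only one such tuple.
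Instead we show that, after restriction to $W$ (Section~\ref{sec:critical}), averaging in $t$ makes a single scale locally bounded with exponents strictly below $p_{j}$.
For fixed maps this is contained in \cite{BCCT2}, where the resulting room is used to extend $L^{\infty}$ bounds for oscillatory integrals.
Our main tool, the normalization lemma in Section~\ref{sec:normalization}, makes the gain uniform in the maps.
It adapts to the present setting the idea of moving Brascamp--Lieb data into almost geometric position, see \cite{GGOW,BGT}.
Section~\ref{sec:selection} concludes with a stopping time argument of the kind used for sparse domination, as in \cite{CDO}.
The second half of Theorem~\ref{thm:criterion} is proved in Appendix~\ref{sec:failure}.

In Sections~\ref{sec:critical}--\ref{sec:selection} implicit constants depend only on $\dim V$, $d$, and the exponents.
If some exponent is infinite, they may also depend on the maps $L_{j}$.

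\section{The smallest critical subspace}
\label{sec:critical}
Finiteness of $\BL$ forces $L_{j}V=H_{j}$ whenever $p_{j}<\infty$, since otherwise $F_{j}$ could be supported on the null set $L_{j}V$.
By \cite[Theorem 2.1]{BCCT2} it also implies
\begin{equation}
\label{eq:BCCT}
\Delta(V)=0,\qquad \Delta(U)\leq0\quad\text{for all subspaces } U\subset V.
\end{equation}

\begin{lemma}
\label{lem:critical}
We have $\Delta(U)\leq d=\Delta(Y)$ for every subspace $U\subset Y$.
There is a critical subspace $W$ contained in all others.
With $W_{0}:=W\cap V$ it satisfies
\[
\pi W=\R^{d},\qquad \Delta(W_{0})=0,\qquad L_{j}W=L_{j}W_{0}\quad\text{if } p_{j}<\infty.
\]
In particular, \eqref{eq:criterion} holds for every $j$ with $p_{j}<\infty$.
\end{lemma}
\begin{proof}
We have $\Delta(Y)=d+\Delta(V)=d$.
For any $U$, by \eqref{eq:BCCT},
\[
\Delta(U) \leq \dim\pi U + \Delta(U\cap V) \leq d,
\]
and equality forces the three displayed properties.
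Next,
\[
\dim L_{j}(U+U')+\dim L_{j}(U\cap U')\leq\dim L_{j}U+\dim L_{j}U',
\]
so $\Delta(U+U')+\Delta(U\cap U')\geq\Delta(U)+\Delta(U')$.
Hence an intersection of critical subspaces is critical, and $W$ exists.
Finally, if $L_{j}W=L_{j}W_{0}$, then every element of $W$ can be moved into $\ker L_{j}$ by subtracting an element of $W_{0}$.
\end{proof}

\begin{lemma}
\label{lem:reduction}
In order to prove \eqref{eq:main} under the assumption \eqref{eq:criterion}, it suffices to consider the case $W=Y$.
\end{lemma}
\begin{proof}
This is the factorization through a critical subspace from \cite[\S4]{BCCT1}.
A shear $(x,t)\mapsto(x+vt,t)$ changes neither \eqref{eq:form} nor \eqref{eq:BL}, so we may assume $W=W_{0}\times\R^{d}$.
Take orthogonal decompositions $V=W_{0}\oplus Z$ and $H_{j}=H_{j}'\oplus H_{j}''$ with $H_{j}':=L_{j}W$.
The maps $L_{j}:W\to H_{j}'$ define forms $\Lambda_{k}'$ and a Brascamp--Lieb constant $\BL'$.
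They satisfy \eqref{eq:criterion}, and $W$ is their only critical subspace.
Let $\BL''$ be the Brascamp--Lieb constant of the maps $L_{j}'':Z\to H_{j}''$ obtained by composing $L_{j}$ with the orthogonal projection.

We have $\BL'\,\BL''\leq\BL$.
To see this, test \eqref{eq:BL} on $F_{j}(h',h'')=G_{j}'(h')G_{j}''(h''/s)$ with nonnegative, continuous, compactly supported $G_{j}',G_{j}''$, and let $s\to0$.
The powers of $s$ cancel because $\sum_{j}p_{j}^{-1}\dim H_{j}''=\dim Z$.

For $z\in Z$ let $F_{j,z}$ be the restriction of $F_{j}(\cdot+L_{j}z)$ to $H_{j}'$.
Then
\[
\Lambda_{k}(F_{1},\dots,F_{m})=\int_{Z}\Lambda_{k}'(F_{1,z},\dots,F_{m,z})\dif z.
\]
The norm $\|F_{j,z}\|_{p_{j}}$ depends only on $L_{j}''z$, so by Fubini's theorem
\[
\int_{Z}\prod_{j}\|F_{j,z}\|_{p_{j}}\dif z \leq \BL''\prod_{j}\|F_{j}\|_{p_{j}}.
\]
Thus \eqref{eq:main} for the forms $\Lambda_{k}'$ implies \eqref{eq:main} for the forms $\Lambda_{k}$.
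\end{proof}

Until the end of Section~\ref{sec:selection} we assume $W=Y$ and \eqref{eq:criterion}.
If $V=\{0\}$, then all $L_{j}$ vanish and $\Lambda_{k}=0$, so we may assume $n:=\dim V\geq1$.
We also discard the indices with $H_{j}=\{0\}$, which only contribute constant factors.

\section{The normalization lemma}
\label{sec:normalization}
For a function $F_{j}$ on $H_{j}$ we write $f_{j}$ for the function $F_{j}\circ L_{j}$ on $V$.
For a cube $I\subset V$ let $DI$ be its concentric dilate by the factor $D$, and let
\[
\avg{f}{q,I}:=\Big(\frac{1}{|I|}\int_{I}|f|^{q}\Big)^{1/q}\quad\text{if } q<\infty,
\qquad
\avg{f}{\infty,I}:=\sup_{V}|f|.
\]
Let $p_{*}$ be the largest finite exponent.
Let $\gamma$ be the smallest positive number of the form $a-\sum_{j}a_{j}/p_{j}$ with integers $0\leq a,a_{j}\leq n+d$.
Put
\begin{equation}
\label{eq:eta}
\eta:=\min\Big\{\frac{\gamma}{n+d},\frac{1}{4np_{*}}\Big\},
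\qquad
q_{j}:=\frac{p_{j}}{1+\eta/2}.
\end{equation}
These numbers do not depend on the maps $L_{j}$.

\begin{lemma}[Normalization]
\label{lem:normalization}
There exist an inner product on $V$, linear maps $v_{j}:\R^{d}\to V$ with $\|v_{j}\|\lesssim1$, and a number $1\leq D\lesssim1$ such that for all $F_{1},\dots,F_{m}$
\begin{equation}
\label{eq:flow-form}
\Lambda_{k}(F_{1},\dots,F_{m})=\int_{V}\int_{\R^{d}}\prod_{j}f_{j}(x+v_{j}t)\,\psi_{k}(t)\dif t\dif x,
\end{equation}
and for every cube $I\subset V$ of side length $2^{k}$
\begin{equation}
\label{eq:improving}
2^{-dk}\int_{I}\int_{|t|\leq2^{k}}\prod_{j}|f_{j}(x+v_{j}t)|\dif t\dif x
\lesssim |I|\prod_{j}\avg{f_{j}}{q_{j},DI}.
\end{equation}
Norms and cubes refer to the new inner product.
\end{lemma}

The measure on $V$ remains the original one.
Its normalization plays no role in \eqref{eq:improving}.
The proof relies on two known inequalities.
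The first is \cite[Theorem 2.3]{BCCT2}, and we only use it qualitatively.

\begin{theorem}
\label{thm:localized}
Let $0<\theta_{j}\leq1$, where $j$ runs over some of the indices.
Suppose that $\dim U\leq\sum_{j}\theta_{j}\dim L_{j}U$ for all subspaces $U\subset V$, and that $\codim_{Y}U\geq\sum_{j}\theta_{j}\codim_{H_{j}}L_{j}U$ for all subspaces $U\subset Y$.
Then there is $C_{0}<\infty$ such that for all $g_{j}\geq0$
\[
\int_{\{y\in Y:|\pi y|\leq1\}}\prod_{j}g_{j}(L_{j}y)^{\theta_{j}}\dif y\leq C_{0}\prod_{j}\Big(\int_{H_{j}}g_{j}\Big)^{\theta_{j}}.
\]
\end{theorem}

The second is the geometric Brascamp--Lieb inequality of Ball \cite{Ball} and Barthe \cite{Barthe}.

\begin{theorem}
\label{thm:geometric}
Let $P_{i}$ be orthogonal projections on a Euclidean space $Y$, and let $a_{i}>0$ satisfy $\sum_{i}a_{i}P_{i}=\Id$.
Then for all $g_{i}\geq0$
\[
\int_{Y}\prod_{i}g_{i}(P_{i}y)^{a_{i}}\dif y\leq\prod_{i}\Big(\int_{P_{i}Y}g_{i}\Big)^{a_{i}}.
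\]
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:normalization}]
Unless stated otherwise, $j$ runs over the indices with $p_{j}<\infty$.
Put $\theta_{j}:=(1+\eta)/p_{j}$.
A proper subspace $U\subset Y$ is not critical, so
\[
\codim U-\sum_{j}p_{j}^{-1}\codim L_{j}U=\Delta(Y)-\Delta(U)\geq\gamma.
\]
The sum on the left is at most $n+d$, and \eqref{eq:eta} yields $\codim U\geq\sum_{j}\theta_{j}\codim L_{j}U$.
The choice $U=\ker L_{j}$ shows that $\theta_{j}\leq1$.
The remaining hypothesis of Theorem~\ref{thm:localized} follows from \eqref{eq:BCCT}.
A translation in $t$ can be absorbed in the functions $g_{j}$.
Summing over translates, we may therefore replace the restriction $|\pi y|\leq1$ in that theorem by the weight $e^{-|\pi y|^{2}}$.

\emph{Choice of the inner product.}
For a tuple $Q=(Q_{j})$ of positive definite operators on the spaces $H_{j}$ let
\[
M(Q):=\pi^{T}\pi+\sum_{j}\theta_{j}L_{j}^{T}Q_{j}L_{j},
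\qquad
\Phi(Q):=\log\det M(Q)-\sum_{j}\theta_{j}\log\det Q_{j}.
\]
Testing the weighted inequality on $g_{j}(h)=e^{-\langle Q_{j}h,h\rangle}$ shows that $M(Q)$ is positive definite and that $\Phi$ is bounded below.
The tuples $Q$ form a complete Riemannian manifold with the metric $\sum_{j}\tr((Q_{j}^{-1}\mathrm{d}Q_{j})^{2})$.
Hence for every $\kappa>0$ the function $\Phi+\kappa\dist(\cdot,\Id)$ attains its minimum, and at a minimizer the gradient of $\Phi$ has norm at most $\kappa$.
For symmetric $X$, the derivative of $\Phi$ at $s=0$ along $Q_{j}^{1/2}e^{sX}Q_{j}^{1/2}$ equals
\[
\theta_{j}\tr\big((Q_{j}^{1/2}L_{j}M(Q)^{-1}L_{j}^{T}Q_{j}^{1/2}-\Id)X\big).
\]
So we can choose $Q$ such that the eigenvalues of each $L_{j}M(Q)^{-1}L_{j}^{T}Q_{j}$ lie in $[1-\eta/4,1+\eta/4]$.

Equip $Y$ with the inner product $\langle M(Q)\cdot,\cdot\rangle$ and $H_{j}$ with $\langle Q_{j}\cdot,\cdot\rangle$, and keep the standard one on $\R^{d}$.
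With adjoints taken in the new inner products we have
\begin{equation}
\label{eq:almost-geometric}
\pi^{*}\pi+\sum_{j}\theta_{j}L_{j}^{*}L_{j}=\Id,
\qquad
(1-\eta/4)\Id\leq L_{j}L_{j}^{*}\leq(1+\eta/4)\Id.
\end{equation}
The constant $C_{0}$ plays no further role.

Let $P_{j}$ be the orthogonal projection onto $(\ker L_{j})^{\perp}$.
Since $L_{j}^{*}L_{j}\geq(1-\eta/4)P_{j}$ and $(1+\eta)(1-\eta/4)\geq1+\eta/2$, we obtain
\begin{equation}
\label{eq:subgeometric}
\pi^{*}\pi+\sum_{j}q_{j}^{-1}P_{j}\leq\Id.
\end{equation}
Taking traces in \eqref{eq:almost-geometric} and using $\sum_{j}p_{j}^{-1}\dim H_{j}=n$ gives
\[
n+d\leq\tr(\pi\pi^{*})+(1+2\eta)n.
\]
So the positive semidefinite operator $\Id-\pi\pi^{*}$ on $\R^{d}$ has trace at most $2\eta n$, and
\begin{equation}
\label{eq:pi}
\Big(1-\frac{1}{2p_{*}}\Big)\Id\leq\pi\pi^{*}\leq\Id.
\end{equation}

\emph{Choice of the maps $v_{j}$.}
By \eqref{eq:pi}, the right inverse $\sigma:=\pi^{*}(\pi\pi^{*})^{-1}:\R^{d}\to V^{\perp}$ of $\pi$ satisfies $|t|\leq|\sigma t|\leq\sqrt2|t|$.
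By \eqref{eq:subgeometric} we have $\|\pi P_{j}\|^{2}\leq1-1/p_{j}$.
Together with \eqref{eq:pi} this gives
\[
\pi(\Id-P_{j})\pi^{*}\geq\frac{1}{2p_{j}}\Id.
\]
Therefore $\pi$ has a right inverse $w_{j}:\R^{d}\to\ker L_{j}$ with $\|w_{j}\|\leq(2p_{j})^{1/2}$.
For the indices with $p_{j}=\infty$ a right inverse $w_{j}$ with values in $\ker L_{j}$ exists by \eqref{eq:criterion}.
Its norm is the only source of dependence on the maps.

For all indices put $v_{j}:=\sigma-w_{j}$.
Then $v_{j}$ takes values in $V$, and $G_{j}:=F_{j}\circ L_{j}$ satisfies
\begin{equation}
\label{eq:G}
G_{j}(x+\sigma t)=f_{j}(x+v_{j}t),\qquad x\in V,\ t\in\R^{d}.
\end{equation}
Since $\sigma t-(0,t)\in V$, a translation in $x$ turns \eqref{eq:form} into \eqref{eq:flow-form}.

\emph{The local estimate.}
By scaling and translation we may assume that $k=0$ and $I$ is centered at the origin.
We use the Lebesgue measures of the new inner product, and we bound the functions with $p_{j}=\infty$ by their suprema.
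The map $(x,t)\mapsto x+\sigma t$ is bi-Lipschitz with constant $\sqrt2$.
By \eqref{eq:G}, the left-hand side of \eqref{eq:improving} is thus controlled by $\int_{B}\prod_{j}|G_{j}|$, where $B\subset Y$ is a centered ball of radius $1\leq R\lesssim1$.

By \eqref{eq:subgeometric} we can write $\Id-\sum_{j}q_{j}^{-1}P_{j}=\sum_{i}\lambda_{i}E_{i}$ with at most $n+d$ orthogonal projections $E_{i}$ of rank one and $0<\lambda_{i}\leq1$.
Note that $G_{j}=G_{j}\circ P_{j}$.
Apply Theorem~\ref{thm:geometric} to the functions $|G_{j}|^{q_{j}}1_{P_{j}B}$ and $1_{E_{i}B}$.
This gives
\[
\int_{B}\prod_{j}|G_{j}|
\lesssim\prod_{j}\Big(\int_{P_{j}B}|G_{j}|^{q_{j}}\Big)^{1/q_{j}}
\lesssim\prod_{j}\Big(\int_{2B}|G_{j}|^{q_{j}}\Big)^{1/q_{j}}.
\]
By \eqref{eq:G} and $\|v_{j}\|\lesssim1$, the last integral is $\lesssim\int_{DI}|f_{j}|^{q_{j}}$ for a suitable $D\lesssim1$.
\end{proof}

\section{The tree estimate}
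\label{sec:tree}
Fix a dyadic grid in $V$ adapted to the inner product of Lemma~\ref{lem:normalization}.
A dyadic cube $I$ of side length $2^{k}$ has \emph{scale} $s(I):=k$.
For $0\leq\ell\leq m$ and arbitrary bounded functions $g_{j}$ on $V$ write
\[
T_{k}(g_{1},\dots,g_{\ell})(x):=\int_{\R^{d}}\prod_{j=1}^{\ell}g_{j}(x+v_{j}t)\,\psi_{k}(t)\dif t.
\]
Let $N:=|\Scales|\geq1$.
The next estimate is closely related to the results of \cite{DKT} and the norm-variation bounds of \cite{DDRST}.
We give a short proof that works in every kernel dimension.
Its central substitution is the one by which Walsh \cite{Walsh} lowers the complexity of ergodic averages.

\begin{proposition}
\label{prop:tree}
For every dyadic cube $J$ and all functions $g_{1},\dots,g_{\ell}$ bounded by $1$,
\[
\sum_{k\in\Scales,\ k\leq s(J)}\int_{J}|T_{k}(g_{1},\dots,g_{\ell})|\lesssim N^{1-2^{-\ell}}|J|.
\]
\end{proposition}
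\begin{proof}
We induct on $\ell$.
For $\ell=0$ the left-hand side vanishes because $\int\psi_{k}=0$.
Let $\ell\geq1$.
All scales below lie in $\Scales$ and are at most $s(J)$.
Choose $|h_{k}|\leq1_{J}$ with $\int h_{k}T_{k}(g_{1},\dots,g_{\ell})=\int_{J}|T_{k}(g_{1},\dots,g_{\ell})|$, and define the dual functions
\[
A_{k}(y):=\int h_{k}(y-v_{\ell}t')\prod_{j<\ell}g_{j}(y+(v_{j}-v_{\ell})t')\,\psi_{k}(t')\dif t'.
\]
They are $O(1)$, they are supported in a fixed dilate of $J$, and for every bounded $g$
\begin{equation}
\label{eq:dual}
\int gA_{k}=\int h_{k}T_{k}(g_{1},\dots,g_{\ell-1},g).
\end{equation}
By \eqref{eq:dual} with $g=g_{\ell}$ and the Cauchy--Schwarz inequality, it suffices to show
\begin{equation}
\label{eq:L2}
\Big\|\sum_{k}A_{k}\Big\|_{2}^{2}\lesssim N^{2-2^{1-\ell}}|J|.
\end{equation}

Let $k'<k$ and $|t|\leq2^{k'}$.
The substitution $t'=t+u$ gives
\[
A_{k}(x+v_{\ell}t)=\int h_{k}(x-v_{\ell}u)\prod_{j<\ell}g_{j}(x+v_{j}t+(v_{j}-v_{\ell})u)\,\psi_{k}(t+u)\dif u.
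\]
Replacing $\psi_{k}(t+u)$ by $\psi_{k}(u)$ causes an error $O(2^{k'-k})$, and the factor involving $h_{k}$ does not depend on $t$.
Put $g_{j}^{u}:=g_{j}\,\overline{g_{j}(\cdot+(v_{j}-v_{\ell})u)}$.
Then \eqref{eq:dual} at scale $k'$ with $g=\overline{A_{k}}$ yields
\[
\Big|\int A_{k'}\overline{A_{k}}\Big|
\lesssim 2^{k'-k}|J|+\int|\psi_{k}(u)|\int_{J}|T_{k'}(g_{1}^{u},\dots,g_{\ell-1}^{u})(x)|\dif x\dif u.
\]
The functions $g_{j}^{u}$ do not depend on $k'$.
We can therefore sum over $k'<k$ by the inductive hypothesis, for each fixed $k$ and $u$, and get $O(N^{1-2^{1-\ell}}|J|)$.
Summing over $k$ and adding the $N$ diagonal terms, each $O(|J|)$, proves \eqref{eq:L2}.
\end{proof}

We now combine this with \eqref{eq:improving}.
Put
\[
\rho:=\eta/4,\qquad r_{j}:=(1+\rho)q_{j},\qquad \epsilon:=\frac{2^{-m}\rho}{m+\rho},
\]
so that $q_{j}<r_{j}<p_{j}$ whenever $p_{j}<\infty$.
As before, $f_{j}=F_{j}\circ L_{j}$ on $V$.

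\begin{corollary}
\label{cor:tree}
Let $\mathcal{T}$ be a collection of dyadic subcubes of a dyadic cube $J$, all with scales in $\Scales$.
Suppose that $\avg{f_{j}}{r_{j},DI}\leq a_{j}$ for all $I\in\mathcal{T}$ and all $j$.
Then
\[
\sum_{I\in\mathcal{T}}\int_{I}|T_{s(I)}(f_{1},\dots,f_{m})|\lesssim N^{1-\epsilon}|J|\prod_{j}a_{j}.
\]
\end{corollary}
\begin{proof}
By a limiting argument and homogeneity we may assume $a_{j}=1$.
For $R\geq1$ split $f_{j}=g_{j}+b_{j}$ with $g_{j}:=f_{j}1_{\{|f_{j}|\leq R\}}$.
Both parts are functions of $L_{j}x$, so \eqref{eq:improving} applies to them.
If $p_{j}=\infty$, then $b_{j}=0$.
Otherwise $|b_{j}|^{q_{j}}\leq R^{-\rho q_{j}}|f_{j}|^{r_{j}}$, so $\avg{b_{j}}{q_{j},DI}\leq R^{-\rho}$ for $I\in\mathcal{T}$.

The difference $T_{k}(f_{1},\dots,f_{m})-T_{k}(g_{1},\dots,g_{m})$ is a sum of $m$ terms.
In each of them one input is $b_{j}$, and the other inputs are dominated by the corresponding $|f_{i}|$.
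For $I\in\mathcal{T}$ and $k=s(I)$, the $L^{1}(I)$ norm of this difference is $O(R^{-\rho}|I|)$ by \eqref{eq:improving}.
Moreover, $\sum_{I\in\mathcal{T}}|I|\leq N|J|$.
Applying Proposition~\ref{prop:tree} to the functions $g_{j}/R$, we bound the sum in question by a multiple of
\[
(R^{m}N^{1-2^{-m}}+R^{-\rho}N)|J|.
\]
It remains to take $R=N^{2^{-m}/(m+\rho)}$.
\end{proof}

\section{Tree selection}
\label{sec:selection}
For a dyadic cube $J$ let $\operatorname{ch}(J)$ be the collection of maximal dyadic cubes $I\subset J$ such that
\[
\avg{f_{j}}{r_{j},DI}>C_{1}\avg{f_{j}}{r_{j},DJ}\quad\text{for some } j,
\]
where $C_{1}\geq1$.
This inequality cannot hold if $p_{j}=\infty$.
Since $DI\subset DJ$, the weak type $(1,1)$ maximal inequality, applied to the functions $|f_{j}|^{r_{j}}1_{DJ}$, lets us choose $C_{1}\lesssim1$ so that
\[
E_{J}:=J\setminus\bigcup\operatorname{ch}(J)\quad\text{satisfies}\quad|E_{J}|\geq|J|/2.
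\]
Let $\mathcal{J}$ be the smallest collection that contains all dyadic cubes of scale $\max\Scales$ and contains $\operatorname{ch}(J)$ together with each $J$.
The sets $E_{J}$, $J\in\mathcal{J}$, are pairwise disjoint.

Assign every dyadic cube $I$ with $s(I)\in\Scales$ to the smallest $J\in\mathcal{J}$ containing it.
The cubes assigned to $J$ satisfy the hypothesis of Corollary~\ref{cor:tree} with $a_{j}=C_{1}\avg{f_{j}}{r_{j},DJ}$.
Write $M_{r}f(x):=\sup_{I\ni x}\avg{f}{r,I}$, the supremum being over all cubes.
By \eqref{eq:flow-form},
\begin{align*}
\sum_{k\in\Scales}|\Lambda_{k}(F_{1},\dots,F_{m})|
&\leq\sum_{k\in\Scales}\int_{V}|T_{k}(f_{1},\dots,f_{m})|\\
&\lesssim N^{1-\epsilon}\sum_{J\in\mathcal{J}}|E_{J}|\prod_{j}\avg{f_{j}}{r_{j},DJ}
\leq N^{1-\epsilon}\int_{V}\prod_{j}M_{r_{j}}f_{j}.
\end{align*}

If $p_{j}<\infty$, then $L_{j}$ identifies $H_{j}$ with the orthogonal complement of $V\cap\ker L_{j}$ in $V$.
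Let $\tilde F_{j}$ be the maximal function $M_{r_{j}}F_{j}$ formed in the resulting Euclidean structure on $H_{j}$.
By Fubini's theorem, $M_{r_{j}}f_{j}\lesssim\tilde F_{j}\circ L_{j}$ on $V$.
Since $r_{j}<p_{j}$, the maximal theorem gives $\|\tilde F_{j}\|_{p_{j}}\lesssim\|F_{j}\|_{p_{j}}$, whatever the normalization of the measure on $H_{j}$.
If $p_{j}=\infty$, let $\tilde F_{j}$ be the constant $\|F_{j}\|_{\infty}$.
Now \eqref{eq:BL}, which extends to the functions $\tilde F_{j}$ by monotone convergence, yields
\[
\int_{V}\prod_{j}M_{r_{j}}f_{j}\lesssim\BL\prod_{j}\|F_{j}\|_{p_{j}}.
\]
This proves \eqref{eq:main}.
In view of Lemmas~\ref{lem:critical} and~\ref{lem:reduction}, Theorem~\ref{thm:main} and the first half of Theorem~\ref{thm:criterion} follow.

\appendix
\section{Forms without cancellation}
\label{sec:failure}
Here we prove the second half of Theorem~\ref{thm:criterion}.
We no longer assume $W=Y$, and constants may depend on everything except $N$.
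After a shear we have $W=W_{0}\times\R^{d}$.

Suppose that \eqref{eq:criterion} fails for the index $i$.
Then $p_{i}=\infty$ by Lemma~\ref{lem:critical}.
Choose a unit vector $\omega\in\R^{d}$ orthogonal to $\pi(W\cap\ker L_{i})$.
There is a linear functional $\lambda$ on $H_{i}$ with
\begin{equation}
\label{eq:sees}
\lambda(L_{i}y)=\omega\cdot\pi y\qquad\text{for } y\in W.
\end{equation}
Let $W'$ be the space of all $y\in Y$ such that $L_{j}y\in L_{j}W$ whenever $p_{j}<\infty$.
Then $W'\supset W$ and $\Delta(W')=d+\dim W'-\dim W$, so $W'=W$ by Lemma~\ref{lem:critical}.
By equivalence of norms on $Y/W$ it follows that
\begin{equation}
\label{eq:dist}
\dist(y,W)\lesssim\sum_{j:\,p_{j}<\infty}\dist(L_{j}y,L_{j}W).
\end{equation}

Let $\Omega:=\{y\in Y:|y|\leq2^{N+1},\ \dist(y,W)\leq1\}$.
By \eqref{eq:sees} and \eqref{eq:dist} there is a constant $C_{2}>0$ such that
\begin{equation}
\label{eq:close}
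|\lambda(L_{i}y)-\omega\cdot\pi y|\leq C_{2}
\qquad\text{if } L_{j}y\in L_{j}\Omega\text{ for all } j.
\end{equation}
Take $F_{j}:=1_{L_{j}\Omega}$ for $j\neq i$ and $F_{i}:=1_{L_{i}\Omega\cap\{\lambda>C_{2}\}}$.
We have $|L_{j}\Omega|\lesssim2^{N\dim L_{j}W}$, and $W$ is critical, so
\[
\prod_{j}\|F_{j}\|_{p_{j}}\lesssim2^{N\dim W_{0}}.
\]

Let $\chi$ be smooth, radial and radially nonincreasing, with $1_{\{|t|\leq1/2\}}\leq\chi\leq1_{\{|t|\leq1\}}$.
The truncated Riesz kernel
\[
K_{N}(t):=\frac{\omega\cdot t}{|t|^{d+1}}\big(\chi(2^{-N}t)-\chi(t)\big)
\]
is a fixed multiple of a sum of bumps of scales $1,\dots,N$.
By \eqref{eq:close}, the product $\prod_{j}F_{j}(L_{j}(x,t))$ vanishes unless $\omega\cdot t>0$, so the integrand of $\Lambda_{K_{N}}$ is nonnegative.
Also by \eqref{eq:close}, the product equals $1$ on $\Omega\cap\{\omega\cdot t>2C_{2}\}$.
For each $|t|\leq2^{N-1}$ the set $\{x:(x,t)\in\Omega\}$ has measure $\gtrsim2^{N\dim W_{0}}$.
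Hence, for large $N$,
\[
\Lambda_{K_{N}}(F_{1},\dots,F_{m})
\gtrsim2^{N\dim W_{0}}\int_{\substack{1\leq|t|\leq2^{N-1}\\ \omega\cdot t>2C_{2}}}\frac{\omega\cdot t}{|t|^{d+1}}\dif t
\gtrsim N\prod_{j}\|F_{j}\|_{p_{j}}.
\]
So \eqref{eq:trivial} has the right order of growth, and the proof of Theorem~\ref{thm:criterion} is complete.

\end{document}
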